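\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}[1]{\def\pflabel{#1}\medbreak\noindent{\it Proof of \ref{#1}:}}{\hfill\fbox{\ref{\pflabel}}\medbreak}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Circle foliations of open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\noindent{\footnotesize 2020 Mathematics Subject Classification\ \ Primary: 57R30\ \ Secondary: 37C27, 57R25}

\section{Introduction}

Call a smooth vector field on a manifold {\it periodic} when it has no zeros and all of its orbits are circles. No bound is placed on the periods, so up to rescaling a periodic field is an oriented $C^\infty$ foliation by circles. In \cite{Ep}, D.~Epstein proved that on a compact 3-manifold every such foliation is a Seifert fibering. Thus most compact 3-manifolds have no periodic field, and the others usually have very few. For a Haken manifold, J.~Kalliongis and D.~McCullough \cite{KM} showed that the components of the space of Seifert fiberings are weakly contractible, a result they attribute to W.~Neumann and F.~Raymond, and with few exceptions there is only one component. For non-Haken manifolds see \cite{HKMR,MS}. We will show that this rigidity disappears when finitely many points are deleted, and that in higher dimensions every open manifold has a periodic field.

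The first case to consider is Euclidean space. It has no fibering with compact connected fibers of positive dimension \cite{BS}, and Epstein asked whether $\R^3$ can nevertheless be foliated by circles. E.~Vogt \cite{V1} constructed such foliations, of low differentiability, on $\R^3$ and on certain other punctured 3-manifolds. In \cite{V2} he foliated Euclidean spaces by compact leaves, of class $C^1$ in codimension~2 and real analytically in higher codimensions. To our knowledge no $C^\infty$ example in codimension~2 has been given. Section~\ref{euclid} contains an explicit one.

\medskip
\noindent{\bf Euclidean Theorem} (Theorem \ref{euclidean}) {\em $\R^3$ has a $C^\infty$ foliation by circles. More generally, $\R^n$ has a $C^\infty$ foliation by $d$-dimensional tori whenever $1\leq d\leq n-2$.}
\medskip

\noindent Our main result is that from dimension~4 on there is no obstruction of any kind.

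\medskip
\noindent{\bf Existence Theorem} (Theorem \ref{existence}) {\em Every open manifold of dimension at least~$4$ has a $C^\infty$ foliation by circles. In fact, every nowhere zero vector field on it is homotopic to a periodic field.}
\medskip

\noindent In dimension~3 we obtain the same conclusion after deleting some points. The result applies, for example, to hyperbolic manifolds.

\medskip
\noindent{\bf Puncturing Theorem} (Theorem \ref{puncture}) {\em Every connected $3$-manifold $M$ without boundary contains a closed discrete set $D$ such that every nowhere zero vector field on $M-D$ is homotopic to a periodic field. If $M$ is closed and has Heegaard genus $g$, then $D$ may be any finite set with more than $g$ points.}
\medskip

\noindent It follows that every closed connected manifold of dimension at least~4 carries a smooth flow with one fixed point and all other orbits closed. In dimension~3, finitely many fixed points suffice (corollary~\ref{closed}). We do not determine which open 3-manifolds have periodic fields without further puncturing, and our fields are not real analytic.

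The periods of our fields are in general not locally bounded. This behavior goes back to G.~Reeb \cite{Re}, and on compact manifolds to D.~Sullivan \cite{Su} and Epstein and Vogt \cite{EV}. We produce it by spinning a foliation toward a piece of boundary, as in Reeb's turbulization. Spinning at a large speed $\omega$ makes the unwanted components of a field have size $1/\omega$. But if these components depend on the angle of rotation, each normal derivative costs a factor of $\omega$, and the result need not be smooth. The new idea is to corrugate the region to be spun, like a bellows, until the foliation in it is exactly invariant under rotation. This can be done for an arbitrary foliation by curves, and it leads to the following.

\medskip
\noindent{\bf Extension Theorem} (Theorem \ref{extension}) {\em Let $N$ be a compact manifold of dimension at least~$3$, let $F$ be a closed two-sided hypersurface in $\partial N$, and let $Z$ be a nowhere zero vector field on $F$. After a diffeomorphism and a rescaling, any nowhere zero vector field on the interior of $N$ extends smoothly over a product neighborhood of $F$ in $\partial N$, where it equals~$Z$.}
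\medskip

The corrugation is done in two stages. Section~\ref{levels} uses Gromov's convex integration \cite{Gr}, with a formula of the kind introduced in \cite{Th}, to prove a variant of the compression theorem \cite{RS}. Section~\ref{folds} reduces the tangencies of a field with a hypersurface to folds. This is in the spirit of \cite{EM}, but we need the folds to be parallel copies of a given manifold, and we give a direct proof. Section~\ref{boundary} carries out the spinning. It allows us to attach round handles, and in section~\ref{handles} we trade ordinary handles for infinite sequences of round ones, using a lemma of D.~Asimov \cite{As}. The remaining theorems are deduced in section~\ref{space}.

Smooth means $C^\infty$. A manifold is {\it open} when it is connected, noncompact and without boundary. From now on a {\it field} is a nowhere zero smooth vector field, and homotopies of fields are through nowhere zero fields. Corners are rounded without comment, and we freely use isotopy extension and the uniqueness of collars and tubular neighborhoods.

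\section{Euclidean spaces}\label{euclid}

The construction in this section is elementary, and is the model for the general one. Let $H=\{x\in\C\mid \re x\geq0\}$, and give $W=H\times S^1$ the foliation by the circles $\{x\}\times S^1$.

\begin{lemma}\label{bellows}
One can add an open annulus $A$ to $W$ to obtain a smooth manifold $W^+$ with boundary $\partial W\sqcup A$, in such a way that $A=\{y=0\}$ in a collar with coordinates $(\vartheta,u,y)\in S^1\times(-\frac12,\frac12)\times[0,1)$, and
\begin{enumerate}
\item[{\rm(i)}] in the collar, the foliation is spanned by a field which agrees with $\partial_\vartheta$ to infinite order along $A$, and
\item[{\rm(ii)}] each circle on which $u$ and $y>0$ are constant is a round circle in one of the planes $\inte H\times\{z\}$.
\end{enumerate}
\end{lemma}

\begin{pf}{bellows}
Take the $S^1$-factor of $W$ to be $\R/16\pi\Z$. Consider the wavy strip
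$$B=\{(r,z)\mid r=4+2\cos z+u,\ |u|\leq\tfrac12,\ z\geq0\}\ .$$
Choose a smooth function $\beta$ with $\beta(r)=0$ for $r\leq3$, $\beta(r)=1$ for $r\geq5$, and $0\leq\beta'<1$. Define $c\colon B\to\R$ by
$$c(r,z)=\begin{cases}2k+1-\beta(r)&\text{for } 2k\pi\leq z\leq(2k+1)\pi\\ 2k+1+\beta(r)&\text{for }(2k+1)\pi\leq z\leq(2k+2)\pi\ .\end{cases}$$
In $B$ we have $r\geq5$ when $z$ is near an even multiple of $\pi$, and $r\leq3$ when $z$ is near an odd multiple. So $c$ is smooth, and it satisfies $\partial c/\partial z=0$, $|\partial c/\partial r|<1$ and $|c-z/\pi|\leq1$. Define $e\colon S^1\times B\to\inte W$ by
$$e(\theta,r,z)=\big(7+c(r,z)+re^{i\theta},\ z \bmod 16\pi\big)\ .$$
For fixed $z$ this is an imbedding, since $|\partial c/\partial r|<1$. When two values of $z$ differ by a nonzero multiple of $16\pi$, the corresponding circles have radii at most $13/2$ and centers at least $14$ apart. Therefore $e$ is an imbedding, and it is proper because $c$ tends to infinity with $z$. Since $\partial c/\partial z=0$, the foliation pulls back to the one whose leaves have $\theta$ and $r$ constant.

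On the open set where $|u|<\frac12$ and $z>1$, use the coordinates $\vartheta=\theta+e^z$, $u$ and $y=1/z$, and add the points with $y=0$. The result is Hausdorff because $e$ is proper. Along a leaf, $d\vartheta/dz=e^z$, $du/dz=2\sin z$ and $dy/dz=-y^2$. So the foliation is spanned by
$$\partial_\vartheta+e^{-1/y}\big(2\sin(1/y)\,\partial_u-y^2\,\partial_y\big)\ ,$$
which proves (i). Property (ii) is clear from the formula for $e$.
\end{pf}

\begin{theorem}\label{euclidean}
If $1\leq d\leq n-2$, then $\R^n$ has a smooth foliation by $d$-dimensional tori. In particular, $\R^n$ has a periodic field for every $n\geq3$.
\end{theorem}

\begin{pf}{euclidean}
By taking products with Euclidean spaces we reduce to $n=d+2$. Let $W_1=W\times T^{d-1}$, and for $i\geq2$ let $W_i$ be a copy of $W^+\times T^{d-1}$. Foliate these by the products of the circles with $T^{d-1}$. Write $W\times T^{d-1}=H\times T^d$, listing the circle factor of $W$ last. Each $W_i$ has a boundary component $A_i'=\partial H\times T^d$. For $i\geq2$ it has a second one, $A_i=(-\frac12,\frac12)\times T^d$, in which we list the $\vartheta$-circle first.

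Glue $A_i'$ to $A_{i+1}$ by the product of a diffeomorphism of intervals with the identity of $T^d$, using $\re x$ and $y$ as collar coordinates. By lemma~\ref{bellows}(i), the foliations fit together to a smooth foliation by tori of the resulting manifold~$V$. It remains to identify $V$.

Put $U_i=W_1\cup\cdots\cup W_i$. We claim that $U_i$ is diffeomorphic to $H\times T^d=A_i'\times[0,\infty)$ by a map which is the identity near $A_i'$. If this holds for $i$, then $U_{i+1}$ is obtained from $W_{i+1}$ by adding an open collar along $A_{i+1}$, so it is diffeomorphic to $W_{i+1}-A_{i+1}$. The claim follows by induction.

Say that a compact set {\it shrinks to} $T$ if isotopies of $V$ carry it into every neighborhood of $T$. Let $T_i^k\subset\inte W_i$ be a torus parallel to the first $k$ factors of $T^d$. By the claim, every compact subset of $\inte U_i$ shrinks to $T_i^d$. For $k\geq1$, pushing $T_i^k$ across $A_i'$ moves it to $\gamma\times T^{k-1}\subset W_{i+1}$, where $\gamma$ is a round circle as in lemma~\ref{bellows}(ii). Since $\gamma$ bounds a round disk, $T_i^k$ shrinks to $T_{i+1}^{k-1}$. After $d$ steps we find that every compact subset of $V$ shrinks to a point, so it lies in the interior of a smooth ball.

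Thus $V$ is an increasing union of smooth balls, each in the interior of the next. By the disk theorem \cite{Pa}, each is obtained from the previous one by adding a collar. Therefore $V$ is diffeomorphic to $\R^{d+2}$.
\end{pf}

\section{Levels which are nowhere tangent}\label{levels}

In this section and the next, $F$ is a closed connected manifold of dimension $n-2\geq1$. Points of $F\times\C$ are written $(p,w)$ with $w=s+it$. A field is written $(a,b)$, where $a$ is tangent to $F$ and $b\in\C$. Put
$$\Sigma=F\times\R\ ,\qquad \Pi=F\times\{s\geq0,\ |t|\leq1\}\ .$$
The submanifolds $F\times\{s\}$ of $\Sigma$ are its {\it levels}. A field is {\it regular} if it is nowhere tangent to a level, that is, if $b\neq0$ on $\Sigma$.

\begin{lemma}\label{step}
Let $Y$ be a regular field. Let $X$ be a field which equals $Y$ outside a compact set $K$ and is nowhere a negative multiple of $Y$. Then there is a diffeomorphism $g$ of $F\times\C$, supported in a given neighborhood of $K$ and arbitrarily $C^0$-close to the identity, such that $g^*X$ is regular.
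\end{lemma}

\begin{pf}{step}
Choose a connection on the bundle $F\times\C\to\C$ for which $Y$ is horizontal along $\Sigma$. Parallel translation along the real axis and then along vertical lines gives new coordinates $(p,w)$, with the same $w$, in which $Y=(0,b_Y)$ along $\Sigma$. Regularity is not affected. Write $X=(a,b)$.

The points of $\Sigma$ where $b$ is a nonpositive real multiple of $b_Y$ form a compact set on which $a\neq0$. Choose $\eta\colon\Sigma\to[0,1]$ equal to $1$ on this set and with compact support in $\{a\neq0\}$. Then $c=(1-\eta)b+\eta b_Y$ has no zeros on $\Sigma$, and $b-c$ is supported in $K\cap\{a\neq0\}$. Using a partition of unity, write $b-c=b_1+\cdots+b_r$ on $\Sigma$, where for each $j$ there is a function $\lambda_j\colon F\to\R$ with $d\lambda_j(a)>0$ on the support of $b_j$.

Fix a smooth periodic function $\ell\colon\R\to\C$ of mean zero with $|\ell|=1$ and $|\arg\ell|\leq3\pi/4$. Let $L$ be a primitive of $\ell$; it is also periodic. The function
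$$\Lambda(\zeta,\tau)=1+\zeta+8|\zeta|^2\ell(\tau)$$
has no zeros on $\C\times\R$. For if $|\zeta|\geq\frac12$ then $8|\zeta|^2>|1+\zeta|$, while if $|\zeta|\leq\frac12$ then $|\arg(1+\zeta)|\leq\pi/6$.

Starting with $w_0(p,s)=s$, we construct maps $w_j\colon\Sigma\to\C$ such that $w_j-s$ and its $s$-derivative are as small as we wish, and such that
$$E_j=b(p,w_j)-d_pw_j\big(a(p,w_j)\big)-\sum_{i>j}b_i(p,s)$$
has no zeros. We have $E_0=c$. Given $w_{j-1}$, put $\zeta=b_j/E_{j-1}$ and
$$w_j=w_{j-1}-\frac{8|\zeta|^2E_{j-1}}{\nu\,d\lambda_j(a(p,w_{j-1}))}\,L(\nu\lambda_j)\ ,$$
where $\nu$ is a large constant. The correction is supported in the support of $b_j$, and there its denominator is positive since $w_{j-1}$ is close to $s$. Its $p$-derivative is bounded independently of $\nu$. Because $\lambda_j$ does not depend on $s$, the correction and its $s$-derivative are $O(1/\nu)$. Differentiating gives
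$$E_j=E_{j-1}\,\Lambda(\zeta,\nu\lambda_j)+O(1/\nu)\ ,$$
with the error supported in a fixed compact set. So $E_j$ has no zeros when $\nu$ is large.

Let $\chi(t)$ be a bump function with small support, equal to $1$ near $0$, and put $g(p,w)=(p,\,w+\chi(t)(w_r(p,s)-s))$. On each plane $\{p\}\times\C$ this is $C^1$-close to the identity, so $g$ is a diffeomorphism. It carries each level to the graph of $w_r(\,\cdot\,,s)$, and $E_r\neq0$ says that $X$ is nowhere tangent to these graphs.
\end{pf}

Now let $X$ be any field on $F\times\C$. There is a homotopy $X^\tau$ with $X^0=\partial_t$ and $X^1=X$, since $S^{n-1}$ is $(n-2)$-connected and $F$ has dimension $n-2$. Fix any such homotopy. Choose $\mu\colon\C\to[0,1]$ equal to $1$ on $\{s\geq2,\ |t|\leq\frac12\}$ and supported in $\{s\geq1,\ |t|\leq\frac34\}$, and define
$$\widetilde X(p,w)=X^{\mu(w)}(p,w)\ .$$

\begin{proposition}\label{regular}
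There is a diffeomorphism $h$ supported in $\Pi$, arbitrarily $C^0$-close to the identity, such that $h^*\widetilde X$ is regular.
\end{proposition}

\begin{pf}{regular}
Write $\mu$ as a locally finite sum of nonnegative functions $\mu_j$ with compact supports, and put $X_j=X^{\mu_1+\cdots+\mu_j}$. If the $\mu_j$ are small enough, then $X_j$ is nowhere a negative multiple of $X_{j-1}$. The field $X_0=\partial_t$ is regular. Starting with the identity map $h_0$, lemma~\ref{step} gives diffeomorphisms $h_j$ such that $h_j^*X_j$ is regular and $h_jh_{j-1}^{-1}$ is supported near the support of $\mu_j$. We may arrange that the displacements of the $h_jh_{j-1}^{-1}$ have a small sum. Then the sequences $h_j$ and $h_j^{-1}$ are eventually constant on each compact set, and $h$ is the limit.
\end{pf}

\section{Folds and invariant neighborhoods}\label{folds}

For a field $X=(a,b)$, let $f_X$ be the restriction of $\im b$ to $\Sigma$. Its zeros are the points where $X$ is tangent to $\Sigma$, so the derivative $Xf_X$ is defined at them. We call a zero a {\it fold} if both $Xf_X$ and $\partial f_X/\partial s$ are nonzero there.

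To produce folds we will replace the real axis by a chain of double spirals. Put $q=(1+i)/2$, and consider the logarithmic spiral
$$S=\{qe^{(1-i)\kappa}\mid\kappa\leq0\}\ .$$
It lies in the square $|\re w|,|\im w|\leq\frac12$, which it leaves at the corner $q$ with horizontal tangent, and it is disjoint from $-S$. In $S\cup\{0\}\cup-S$, replace the part lying in a small disk about $0$ by a connecting arc through $0$, to obtain a smooth imbedded arc $D$ from $-q$ to $q$. By general position, we may assume that the tangent of $D$ at $0$ is not horizontal, and that the curvature is nonzero wherever the tangent is horizontal.

Cut off the linear vector field $(1-i)w$ outside a slightly larger disk, and let $\phi_\kappa$ be its flow. It preserves $S$ and $-S$. For $\kappa\leq0$, the arc $\phi_\kappa(D)$ consists of parts of the two spirals together with a smaller copy of the connecting arc, rotated through the angle $-\kappa$. Since the spirals have nonzero curvature, we have
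\begin{enumerate}
\item[$(*)$] the tangent of $\phi_\kappa(D)$ at $0$ is not parallel to $e^{-i\kappa}$, and the curvature is nonzero wherever the tangent is parallel to $e^{-i\kappa}$.
\end{enumerate}
The complex conjugate arc $\overline D$ and flow $\overline\phi_\kappa$ have the same property with $e^{i\kappa}$.

For $j\geq2$, place $D+j$ in the strip $|\re w-j|\leq\frac12$ when $j$ is even, and $\overline D+j$ when $j$ is odd. Consecutive arcs meet with the same tangent and the same nonzero curvature, so we can smooth the junctions keeping the curvature nonzero. Join the first arc, within the strip for $j=1$, to the ray $(-\infty,\frac12]$. The resulting curve is $\Gamma(\R)$ for a diffeomorphism $\Gamma$ of $\C$ supported in $\{\re w\geq0,\ |\im w|\leq1\}$. We choose $\Gamma$ to preserve the strips, to fix the integers $j\geq2$, and to commute with translation by $2$ on $\re w\geq\frac32$.

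\begin{lemma}\label{spirals}
Let $X$ be a regular field. There are a diffeomorphism $g$, supported in $\Pi$ and arbitrarily $C^0$-close to the identity, and positive numbers $s_2<s_3<\cdots$ tending to infinity, with the following properties.
\begin{enumerate}
\item[{\rm(i)}] $g^*X$ is regular, and is transverse to $\Sigma$ along each $F\times\{s_j\}$.
\item[{\rm(ii)}] All tangencies of $g^*X$ with $F\times[s_2,\infty)$ are folds.
\end{enumerate}
\end{lemma}

\begin{pf}{spirals}
We give the proof when $b$ has a continuous real argument $\varphi$ on $\Sigma$. This is automatic if $X=\partial_t$ for $s\leq0$, and we include that condition as a hypothesis, here and in the applications. Given a smooth $\epsilon\colon\R\to(0,1)$, replace $w$ by the coordinate
$$\xi=\int_0^s\frac{ds}{\epsilon(s)}+\frac{it}{\epsilon(s)}\ ,$$
and let $s_j$ be the value of $s$ at which $\re\xi=j$. In these coordinates
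$$\epsilon X=\big(\epsilon a,\ b-i\,\epsilon'(s)\im\xi\,\re b\big)\ .$$
So on $F\times\{|\xi-j|\leq3\}$, the field $\epsilon X$ is $C^1$-close to $X_j=(0,b(p,s_j))$, provided that $\epsilon$, $\epsilon'$ and $\epsilon''$ are small near $s_j$.

For $j\geq2$, put $\kappa_j(p)=-(-1)^j\varphi(p,s_j)-2\pi m_j$, where $m_j$ is the least integer for which $\kappa_j\leq0$ on $F$. Define $g$ on the plane $\{p\}\times\C$, in the coordinate $\xi$, to be $\Gamma$ followed by a copy of $\phi_{\kappa_j(p)}$ centered at each even $j\geq2$ and a copy of $\overline\phi_{\kappa_j(p)}$ centered at each odd $j\geq3$.

In the $j$th strip, $g^*X_j$ is regular and has no $F$-component. When $j\geq2$, property $(*)$ shows that it is transverse to $\Sigma$ at $\xi=j$ and that all its tangencies in the strip are folds. These conditions are $C^1$-open, so they hold for $g^*X$ if $\epsilon X$ is close enough to $X_j$.

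For $j\geq2$, the field $X_j$ and the restriction of $g$ to the $j$th strip are determined, up to translation, by $s_j$, $m_j$ and the parity of $j$. So they range over a compact family, independent of $\epsilon$, while $s_j$ stays in a bounded interval. The same is true for $j\leq1$, where $g=\Gamma$. It therefore suffices to make $\epsilon$, $|\epsilon'|$ and $|\epsilon''|$ less than a certain positive continuous function of $s$. A sum of translates of a bump function, with small enough coefficients, has this property.
\end{pf}

A field on a subset of $\C$ will also be regarded as a field on its product with $F$, independent of $p$ and with no $F$-component.

\begin{proposition}\label{invariant}
Let $X$ and $\widetilde X$ be as in proposition~\ref{regular}. There are a diffeomorphism $h$ supported in $\Pi$, a half-strip $\Omega=\{s\geq s_0,\ |t|\leq\frac12\}$ with $s_0>0$, and a field $v$ and function $\lambda$ on $\Omega$, such that
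\begin{enumerate}
\item[{\rm(i)}] $h^*\widetilde X$ is regular,
\item[{\rm(ii)}] $\mu=1$ on $h(F\times\Omega)$, and $h^*X$ is a positive multiple of $v$ on $F\times\Omega$, and
\item[{\rm(iii)}] $v(\lambda)=1$ and $|\lambda-s|\leq2$.
\end{enumerate}
\end{proposition}

\begin{pf}{invariant}
We obtain $h$ as a composition, and write $Y$ for the pullback of $\widetilde X$ at each stage. First apply proposition~\ref{regular} and lemma~\ref{spirals}, with diffeomorphisms close to the identity. Between two consecutive levels $F\times\{s_j\}$, the zero set of $f_Y$ is then a finite covering of $F$ whose sheets are ordered by $s$. So it is a finite union of graphs over~$F$.

Let $T$ be one of these graphs. Since $Yf_Y\neq0$, the field $Y$ is nowhere tangent to $T$. Hence there are coordinates $(p,x,z)$ near $T$ with $T=\{x=z=0\}$ and $Y=\partial_z$, in which $\Sigma$ has the form $x=k(p,z)$. Along $z=0$ we have $k=k_z=0$ and $k_{zz}\neq0$. Changing the sign of $x$ if necessary, and replacing $z$ by the smooth function $\operatorname{sign}(z)\sqrt{k(p,z)}$, we get coordinates in which
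$$\Sigma=\{x=z^2\}\quad\text{and $Y$ is a positive multiple of $\partial_z$.}$$
Now $(p,z)$ is a bicollar of $T$ in $\Sigma$. After an isotopy of $\Sigma$ supported between consecutive levels $F\times\{s_j\}$, extended to a thin neighborhood of $\Sigma$, we may assume that each $T$ is a level $F\times\{s_T\}$, and that the nearby point $(p,s)$ of $\Sigma$ has bicollar coordinates $(p,\pm(s-s_T))$. The field $Y$ is still regular, since away from the folds it is transverse to $\Sigma$. Rescale it to equal $\partial_z$ near each $T$.

We define a planar model. Near $s_T$ in $\C$, introduce coordinates $(x,z)$ by $s=s_T\pm z$ and $t=\pm(x-z^2)$, where the first sign is the one above and the second matches the coorientation of $\Sigma$. Put $v=\partial_z$ there. Extend $v$ over a neighborhood of $[s_2,\infty)$ so that between the points $s_T$ it crosses the real axis transversely, in the direction in which $Y$ crosses $\Sigma$.

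Define a map $e$ near $F\times[s_2,\infty)$ as follows. Near each $T$, let it identify the two sets of coordinates $(p,x,z)$. Elsewhere, let it be the identity on $\Sigma$ and carry the flow of $v$ to the flow of $Y$. The two definitions agree near $\Sigma$ where both apply, and $e^*Y=v$. Since $e$ fixes $\Sigma$ and preserves its sides, the uniqueness of tubular neighborhoods gives a diffeomorphism which fixes $\Sigma$, is supported near $F\times(s_2,\infty)$, and agrees with $e$ near $F\times[s_3,\infty)$. Pulling back by it, we have $Y=v$ on the product of $F$ with a neighborhood of $[s_3,\infty)$.

Choose $\lambda_0(s)$ with $|\lambda_0-s|\leq1$ and with $\lambda_0'\re v>0$ at each $s_T$. Put $\lambda=\lambda_0(s)+C(s)\im v(s)\,t$. On the real axis,
$$v(\lambda)=\lambda_0'\re v+C\,(\im v)^2\ ,$$
which is positive if the function $C$ is large enough. On a thinner neighborhood of $[s_3,\infty)$ we may therefore rescale $v$ to obtain (iii). Finally, for large $s_0$, compose with a diffeomorphism of $\C$ supported in $\{s\geq0,\ |t|\leq1\}$ which fixes the real axis, preserves $s$, and compresses $\Omega$ into this neighborhood. If the neighborhood is thin enough, then $h(F\times\Omega)$ lies where $\mu=1$.
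\end{pf}

\section{Extension to the boundary}\label{boundary}

Let $N$ be a compact $n$-manifold with $n\geq3$. Let $F$ be a closed $(n-2)$-manifold, with $F\times\R$ imbedded in $\partial N$, and put $A=F\times(-\frac12,\frac12)$. Fix a collar $\partial N\times[0,\infty)$ with coordinate $y$. Let $Z$ be a field on $F$, which we also regard as a field on $F\times\R\times[0,\infty)\subset N$.

\begin{theorem}\label{extension}
For every field $X$ on $\inte N$, there are a diffeomorphism $g$ of $\inte N$ and a field $X'$ on $\inte N\cup A$ such that
\begin{enumerate}
\item[{\rm(i)}] outside the collar, $g$ is the identity and $X'=X$,
\item[{\rm(ii)}] on $\inte N$, $X'$ is a positive multiple of $g_*X$, and
\item[{\rm(iii)}] $X'$ agrees with $Z$ to infinite order along $A$.
\end{enumerate}
Moreover, suppose we are given a field $Y$ on $N$ which extends $Z$, and a homotopy from $X$ to $Y$ on $\inte N$. Then $X'$ can be chosen to be homotopic to $Y$, by a homotopy which is stationary on $A$ and agrees with the given one outside the collar.
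\end{theorem}

\begin{pf}{extension}
The components of $F$ can be treated separately, so assume that $F$ is connected. Let $t$ be the coordinate on $\R$ and put $s=-\log y$. This identifies $F\times\C$ with an open subset of $\inte N$, and $\Pi$ with a closed subset. If $Y$ is given, take the homotopy $X^\tau$ of section~\ref{levels} to be the linear homotopy from $\partial_t$ to $Z$, followed by the reverse of the given homotopy. Apply proposition~\ref{invariant}.

Let $\beta\geq0$ be a compactly supported function on $\R$ which is positive on $[-1,1]$. For each integer $k$, the vector field $\beta(\lambda-k)\,v$ has compact support in $\Omega$. Choose $c_k>0$ so that $c_k\beta(\lambda-k)\,v$ has $C^{|k|}$-norm at most $2^{-|k|}$ in the coordinates $(y,t)$, and put $\rho(x)=\sum c_k\beta(x-k)$. Then $\rho>0$, and $\rho(\lambda)\,v$ extends smoothly to $y=0$, where it vanishes to infinite order.

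Let $\Psi$ be a primitive of $1/\rho$. Choose a smooth function $\chi$ on $\C$, supported in the interior of $\Omega$ and equal to $1$ near each point of $\{y=0,\ |t|<\frac12\}$. Writing $\zeta_r$ for the flow of $Z$ on $F$, define
$$\Theta(p,w)=\big(\zeta_{\chi\Psi(\lambda)}(p),\,w\big)\ ,\qquad g=\Theta h^{-1}\ .$$
Both are supported in $\Pi$, so they extend to $\inte N$. Since $v$ is independent of $p$ and has no $F$-component,
$$\Theta_*v=v+v\big(\chi\Psi(\lambda)\big)\,Z\ .$$
Near $A$ this equals $v+Z/\rho(\lambda)$. So a suitable positive multiple $X'$ of $g_*X$ equals $Z+\rho(\lambda)\,v$ near $A$, and equals $X$ outside $\Pi$. This proves (i), (ii) and~(iii).

For the last assertion, let $N_0$ be the complement of $\{y<1\}$ in $N$, and let $C$ be the cylinder $F\times\{t=0\}\times\{0\leq y\leq1\}$. Then $\inte N\cup A$ deformation retracts to $N_0\cup C\cup A$, and $X'=X$ on $N_0$. So it suffices to extend the given homotopy from $N_0$ over $C$, keeping it stationary at $y=0$. Regard a field along $C$ as a path of nowhere zero sections of $TF\oplus\R^2$, running from $y=1$ to $y=0$. We must show that $X'|_C$ is homotopic, relative to its ends, to the path traced by the given homotopy at $y=1$.

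Let $\widetilde X'$ be obtained from $\widetilde X$ by the same diffeomorphism and rescaling. On the part $0\leq s\leq s_0$ of $C$ it has $b\neq0$, and at both ends of this part $a=0$ and the direction of $b$ is independent of $p$. Linear homotopies of $a$ and of $\log b$ deform it, up to scale, to a path in $\R^2$ independent of $p$. On the rest of $C$ it is, up to scale, a combination of $v$ and $Z$ with coefficients independent of $p$. So $\widetilde X'|_C$ is homotopic to a path in the complement of $0$ in the 3-dimensional space spanned by $\partial_y$, $\partial_t$ and $Z$. It is therefore homotopic to the linear path from $\partial_t$ to $Z$.

The fields $X^{\mu+\tau(1-\mu)}$ give a homotopy from $\widetilde X'|_C$ to $X'|_C$, which is stationary near $y=0$ and equals $X^\tau$ at $y=1$. Hence $X'|_C$ is homotopic to the reverse of $X^\tau$ followed by the linear path from $\partial_t$ to $Z$. By the choice of $X^\tau$, this is homotopic to the required path.
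\end{pf}

\section{Round handles and ordinary handles}\label{handles}

All manifolds in this section have dimension $n\geq3$. Let $V$ be an open subset of a manifold $V'$ without boundary. We say that $V\subset V'$ is {\it admissible} if it has the following property. Suppose given a periodic field $X$ on $V$, a field $Y$ on $V'$, a homotopy from $X$ to $Y|_V$, and a compact set $K\subset V$. Then there exist a periodic field $X'$ on $V'$, a homotopy from $X'$ to $Y$, and an imbedding $\iota\colon V\to V'$ such that
\begin{enumerate}
\item[(1)] $\iota$ carries each orbit of $X$ onto an orbit of $X'$, and
\item[(2)] on $K$, $\iota$ is the inclusion, $X'=X$, and the two homotopies agree.
\end{enumerate}
We say that $V\subset V'$ is {\it trivial} if for each compact $K\subset V$ there is a diffeomorphism $V\to V'$ which is the identity on $K$. Adding a collar or a cancelling pair of handles to a compact manifold gives a trivial inclusion of interiors.

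\begin{lemma}\label{transfer}
Let $V$ be the interior of a compact manifold, with $V\subset V'$ and $V\subset V''$. Suppose that for each compact $K\subset V$ there is a diffeomorphism $V''\to V'$ which is the identity on $K$. If $V\subset V''$ is admissible, then so is $V\subset V'$. In particular, trivial inclusions of $V$ are admissible.
\end{lemma}

\begin{pf}{transfer}
Enlarge $K$ to be the complement of an open collar, and choose $g\colon V''\to V'$ equal to the identity near $K$. Since $V$ deformation retracts to $K$, the given homotopy on $K$ extends to a homotopy from $X$ to $g^*Y$ on $V$. Apply the admissibility of $V\subset V''$, and carry the result to $V'$ by $g$.
\end{pf}

\begin{lemma}\label{union}
If all the inclusions $V_1\subset V_2\subset\cdots$ are admissible, then so is $V_1\subset\bigcup V_i$. If they are all trivial, then so is $V_1\subset\bigcup V_i$.
\end{lemma}

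\begin{pf}{union}
Construct periodic fields $X_i$ on $V_i$, homotopies to $Y$, and imbeddings $\iota_i\colon V_i\to V_{i+1}$ inductively, using compact sets $K_i\subset V_i$ with $K_1=K$ and $K_i\subset\inte K_{i+1}$. We may choose the $K_i$ so that they exhaust $\bigcup V_i$, and so that each compact subset of each $V_l$ is carried into $K_i$ by $\iota_{i-1}\cdots\iota_l$ for all large $i$. Then the fields, the homotopies and the compositions $\iota_i\cdots\iota_l$ are all eventually constant on compact sets. Let $X'$ be the limit of the fields.

A point $x\in K_l$ lies on a compact orbit of $X_l$. The image of this orbit under $\iota_{i-1}\cdots\iota_l$ is an orbit of $X_i$ which still contains $x$. For large $i$ it lies in $K_i$, so it is an orbit of $X'$. Thus $X'$ is periodic, and in the same way $\iota=\lim\iota_i\cdots\iota_1$ carries orbits onto orbits.

For trivial inclusions, make the same choices with diffeomorphisms $\iota_i$. The limit imbedding is surjective, since its image contains every $K_i$.
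\end{pf}

A {\it round $k$-handle} is a copy of $R=S^1\times D^k\times D^m$, where $k+m=n-1$, attached along $S^1\times S^{k-1}\times D^m$.

\begin{lemma}\label{round}
If $N$ is compact and $R$ is a round $k$-handle with $1\leq k\leq n-2$, then $\inte N\subset\inte(N\cup R)$ is admissible.
\end{lemma}

\begin{pf}{round}
Put $P=S^1\times S^{k-1}$, and extend the attaching map to $P\times\R^m\subset\partial N$. Choose a closed hypersurface $S\subset\R^m$ with a bounded bicollar $S\times\R$ such that $D^m\subset S\times(-\frac12,\frac12)$. One may take a point if $m=1$ and a large sphere otherwise. Let $F=P\times S$, and let $Z$ be the generator $\partial_\theta$ of rotation in the $S^1$-factor. Choose a collar of $\partial N$ which misses a neighborhood of $K$.

The union of $R$ with the part of the collar over $P\times\R^m$ has the homotopy type of a circle, and $S^{n-1}$ is simply connected. So after a homotopy supported away from $K$, we may assume that $Y=\partial_\theta$ on $R$ and on the part of the collar over $F\times\R$. Apply theorem~\ref{extension}. We have
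$$\inte(N\cup R)=\inte N\cup\big(S^1\times D^k\times\inte D^m\big)\ ,$$
where the second piece is attached along a subset of $A$. By theorem~\ref{extension}(iii), $X'$ extends smoothly by $\partial_\theta$ over the second piece. The orbits in that piece are circles, and the orbits in $\inte N$ are the images under $g$ of the orbits of $X$. Take $\iota=g$, and extend the homotopy by the stationary one.
\end{pf}

The next lemma is a case of the fundamental lemma of round handles in~\cite{As}.

\begin{lemma}\label{asimov}
Let $h$ be a $k$-handle attached to $N$, where $2\leq k\leq n-1$, and let $h_0$ be a trivial $(k-1)$-handle attached in a small ball of $\partial N$ next to $h$. Then $N\cup h\cup h_0$ is diffeomorphic to the union of $N$ with a round $(k-1)$-handle, by a map which is the identity outside an arbitrarily thin collar of $\partial N$.
\end{lemma}

\begin{pf}{asimov}
We recall the argument. Write $h_0=D^{k-1}\times D^{m+1}$. A round circle in $D^{m+1}$, thickened to $S^1\times D^m$, gives a round handle $R_0\subset h_0$. Cutting the circle into two arcs cuts $R_0$ into a thinner copy of $h_0$ and a $k$-handle attached along an unknotted, trivially framed sphere. Form the connected sum of the framed attaching manifold of $R_0$ with the framed attaching sphere of $h$. Use a path which starts over the second arc and leads away from the disk bounded by the circle. The sum is again a framed $S^1\times S^{k-2}$. The round handle attached along it is cut into a copy of $h_0$ and a $k$-handle whose attaching map is isotopic to that of~$h$.
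\end{pf}

\begin{proposition}\label{handle}
Let $h$ be a $k$-handle attached to a compact manifold $N$, where $k\leq n-1$. Then $\inte N\subset\inte(N\cup h)$ is admissible, except possibly when $n=3$ and $k=1$.
\end{proposition}

\begin{pf}{handle}
For $k=0$ this follows from theorem~\ref{euclidean}, since any two fields on $\R^n$ are homotopic.

Suppose that $2\leq k\leq n-1$. Put $N_0=N$ and $N_0'=N\cup h$. Inductively, form $N_{i+1}$ from $N_i'$ by attaching a trivial $(k-1)$-handle next to the last $k$-handle, and form $N_{i+1}'$ from $N_{i+1}$ by attaching a $k$-handle which cancels it. By lemmas~\ref{asimov}, \ref{round} and~\ref{transfer}, each $\inte N_i\subset\inte N_{i+1}$ is admissible. By lemma~\ref{union}, so is the inclusion of $\inte N$ into
$$V=\bigcup\inte N_i=\bigcup\inte N_i'\ .$$
Each $\inte N_i'\subset\inte N_{i+1}'$ is trivial, so $\inte(N\cup h)\subset V$ is trivial. Lemma~\ref{transfer} now shows that $\inte N\subset\inte(N\cup h)$ is admissible.

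Finally, let $h=D^1\times D^{n-1}$ be a 1-handle. The disk $D^{n-1}$ is the union of $S^1\times D^{n-2}$ with a 2-handle. Multiplying by $D^1$ gives
$$N\cup h=N\cup(\text{round 1-handle})\cup(\text{3-handle})\ .\leqno(**)$$
When $n\geq4$, the 3-handle is covered by the previous case.
\end{pf}

\section{The space of circle foliations of an open manifold}\label{space}

\begin{theorem}\label{existence}
Let $M$ be an open manifold of dimension $n\geq4$. Then every field on $M$ is homotopic to a periodic field. In particular, $M$ has a smooth foliation by circles.
\end{theorem}

\begin{pf}{existence}
An open $n$-manifold has a proper nonnegative Morse function with no critical points of index $n$ \cite{Ph}. So $M$ is an increasing union of interiors of compact submanifolds $\emptyset=N_0\subset N_1\subset\cdots$, each obtained from the previous one by adding a collar or a handle of index less than $n$. By proposition~\ref{handle} and lemmas~\ref{transfer} and~\ref{union}, the inclusion $\emptyset\subset M$ is admissible. This is the first assertion. The second follows because every open manifold has a nowhere zero vector field.
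\end{pf}

\begin{theorem}\label{puncture}
Every connected $3$-manifold $M$ without boundary contains a closed discrete set $D$ such that every field on $M-D$ is homotopic to a periodic field. If $M$ is closed and has Heegaard genus $g$, then $D$ may be any finite set with more than $g$ points.
\end{theorem}

\begin{pf}{puncture}
Take the handle decomposition given by a proper nonnegative Morse function, and decompose each 1-handle as in $(**)$. Let $D$ consist of the centers of all the 3-handles, old and new. Then $M-D$ is diffeomorphic to the complement of the closed 3-handles. This complement is an increasing union of interiors of compact manifolds, each obtained from the previous one by adding collars, a 0-handle, a round 1-handle or a 2-handle. All of these inclusions are admissible, and lemma~\ref{union} applies.

If $M$ is closed, it has decompositions with one 3-handle and any number $l\geq g$ of 1-handles, for which $D$ has $l+1$ points. Any two subsets of $M$ with $l+1$ points differ by a diffeomorphism.
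\end{pf}

A field on the complement of a finite set can be multiplied by a positive function so that it extends smoothly by zero. This yields

\begin{corollary}\label{closed}
Every closed connected manifold of dimension at least~$4$ has a smooth flow with exactly one fixed point and all other orbits circles. Every closed connected $3$-manifold of Heegaard genus $g$ has a smooth flow with exactly $g+1$ fixed points and all other orbits circles.
\end{corollary}

Let $\mathcal P(M)$ be the space of periodic fields on $M$, with the compact-open $C^\infty$-topology. An open $n$-manifold has the homotopy type of an $(n-1)$-complex. So its homotopy classes of fields correspond to the elements of $H^{n-1}(M;\Z^w)$, where the coefficients are twisted by the orientation character.

\begin{corollary}\label{components}
Let $M$ be an open manifold of dimension $n\geq4$, or one of the punctured $3$-manifolds of theorem~\ref{puncture}. Then the set of path components of $\mathcal P(M)$ maps onto $H^{n-1}(M;\Z^w)$.
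\end{corollary}

For example, let $\Sigma$ be a closed orientable Seifert-fibered Haken manifold of Heegaard genus $g$, such that every diffeomorphism is isotopic to a fiber-preserving one. Its space of Seifert fiberings is weakly contractible \cite{KM}. After $g+1$ points are deleted, the space of circle foliations has infinitely many path components.

\begin{thebibliography}{99}
\bibitem{As} D. Asimov, Round handles and non-singular Morse--Smale flows, {\it Ann. of Math.} 102 (1975), 41--54.
\bibitem{BS} A. Borel and J.-P. Serre, Impossibilit\'e de fibrer un espace euclidien par des fibres compactes, {\it C. R. Acad. Sci. Paris} 230 (1950), 2258--2260.
\bibitem{EM} Y. Eliashberg and N. Mishachev, Wrinkled embeddings, {\it Contemp. Math.} 498 (2009), 207--232.
\bibitem{Ep} D. B. A. Epstein, Periodic flows on three-manifolds, {\it Ann. of Math.} 95 (1972), 66--82.
\bibitem{EV} D. B. A. Epstein and E. Vogt, A counterexample to the periodic orbit conjecture in codimension 3, {\it Ann. of Math.} 108 (1978), 539--552.
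\bibitem{Gr} M. Gromov, {\it Partial Differential Relations}, Springer, 1986.
\bibitem{HKMR} S. Hong, J. Kalliongis, D. McCullough and J. H. Rubinstein, {\it Diffeomorphisms of Elliptic 3-Manifolds}, Lecture Notes in Math. 2055, Springer, 2012.
\bibitem{KM} J. Kalliongis and D. McCullough, Fiber-preserving imbeddings and diffeomorphisms, arXiv preprint, 1998.
\bibitem{MS} D. McCullough and T. Soma, The Smale conjecture for Seifert fibered spaces with hyperbolic base orbifold, {\it J. Differential Geom.} 93 (2013), 327--353.
\bibitem{Pa} R. Palais, Extending diffeomorphisms, {\it Proc. Amer. Math. Soc.} 11 (1960), 274--277.
\bibitem{Ph} A. Phillips, Submersions of open manifolds, {\it Topology} 6 (1967), 171--206.
\bibitem{Re} G. Reeb, {\it Sur certaines propri\'et\'es topologiques des vari\'et\'es feuillet\'ees}, Actualit\'es Sci. Ind. 1183, Hermann, 1952.
\bibitem{RS} C. Rourke and B. Sanderson, The compression theorem I, {\it Geom. Topol.} 5 (2001), 399--429.
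\bibitem{Su} D. Sullivan, A counterexample to the periodic orbit conjecture, {\it Publ. Math. IH\'ES} 46 (1976), 5--14.
\bibitem{Th} M. Theilli\`ere, Convex integration theory without integration, {\it Math. Z.} 300 (2022), 2737--2770.
\bibitem{V1} E. Vogt, A foliation of $\R^3$ and other punctured 3-manifolds by circles, {\it Publ. Math. IH\'ES} 69 (1989), 215--232.
\bibitem{V2} E. Vogt, Existence of foliations of Euclidean spaces with all leaves compact, {\it Math. Ann.} 296 (1993), 159--178.
\end{thebibliography}
\end{document}
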